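\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathbf M}
\newcommand{\I}{\mathbf I}
\newcommand{\F}{\mathbf F_\Om}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cart}{\mathrm{cart}}
\newcommand{\Cart}{\mathrm{Cart}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\mres}{\mathbin{\llcorner}}

\title{Every Cartesian current is a double limit of smooth graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

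\begin{document}
\maketitle

\begin{abstract}
Given a bounded Lipschitz domain $\Om\subset\R^n$, we prove that the Cartesian currents in $\Om\times\R^m$ form the smallest class that contains the smooth graphs and is closed under weak convergence with equibounded mass and $L^1$ norm. Thus the classes $\cart$ and $\Cart$ of Giaquinta, Modica and Sou\v cek coincide in every dimension and codimension. Two passages to the limit suffice, while one is known not to. We extend the result to maps between manifolds, with prescribed boundary values and homotopy class, where the only obstruction is the homology class of the graph. We also find the optimal order of the area needed to approximate a Cartesian current with a given precision.
\end{abstract}

\noindent{\bf AMS (MOS) 2020 subject classification:} 49Q15, 49J45, 49Q05, 28A75.

\section{Introduction}\label{sec:intro}

Let $\Om\subset\R^n$ be a bounded connected open set with Lipschitz boundary, and let $v\in C^1(\Om;\R^m)$. Integration over the graph of $v$ defines an $n$-current $G_v$ in $\Om\times\R^m$, whose mass is the area
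\begin{equation}
\mathcal A(v;\Om):=\M(G_v)=\int_\Om\sqrt{\det(\mathrm{Id}+\nabla v^T\nabla v)}\,dx .
\end{equation}
The usual extension to nonsmooth maps is the relaxed area
\[
\overline{\mathcal A}_{L^1}(u;\Om):=\inf\Big\{\liminf_{k\to+\infty}\mathcal A(v_k;\Om):(v_k)\subset C^1(\Om;\R^m),\ v_k\to u\text{ in }L^1\Big\}.
\]
For $n,m\ge2$ this functional is nonlocal \cite{AD}, and computing it is hard even for the triple junction and the vortex \cite{S,BES}. Bellettini, Carano and Scala \cite{BCS} obtained explicit formulas by replacing $L^1$ convergence with strict $BV$ convergence; for later developments see \cite{CM,Sc,MS}. In both topologies the basic question is which objects can arise from graphs of equibounded area.

The theory of Giaquinta, Modica and Sou\v cek \cite{GMS89,GMS} proposes two answers. The first is axiomatic. Let $\pi(x,y):=x$. The class $\cart(\Om\times\R^m)$ of \emph{Cartesian currents} consists of the integer rectifiable $n$-currents $T$ of finite mass, without boundary in $\Om\times\R^m$, such that
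\begin{equation}\label{eq:axioms}
\pi_\#T=\cur{\Om},\qquad T(\varphi\,dx)\ge0\quad\text{for all }\varphi\ge0,
\end{equation}
and such that the map $u_T$ determined by $T(\varphi\,dx)=\int_\Om\varphi(x,u_T(x))\,dx$ is summable.

The second answer is by approximation. For $\mathcal E\subset\cart(\Om\times\R^m)$ set
\begin{equation}\label{eq:cl}
\cl(\mathcal E):=\Big\{T:\ T_k\rightharpoonup T\text{ for some }(T_k)\subset\mathcal E\text{ with }\sup_k\big(\M(T_k)+\|u_{T_k}\|_{L^1}\big)<+\infty\Big\},
\end{equation}
and call $\mathcal E$ \emph{closed} if $\cl(\mathcal E)=\mathcal E$. The bound in \eqref{eq:cl} depends on the sequence, so $\cl(\mathcal E)$ need not be closed. Let $\mathcal G$ be the set of graphs of smooth summable maps with finite area. Then $\Cart(\Om\times\R^m)$ is the smallest closed set containing $\mathcal G$.

By the closure theorem \cite[Section 4.2.2]{GMS} we have $\Cart\subset\cart$. The converse inclusion amounts to saying that the axioms miss no property of smooth graphs that is stable under these limits. It holds for $m=1$ \cite[Section 4.2.4]{GMS}. In higher codimension the known results point the other way. There are homotopical obstructions to approximation in area \cite{GMS93}, which were reduced to planar slices in \cite{Mu01}. Mucci \cite{Mu98} found Cartesian currents that do not belong to $\cl(\mathcal G)$. For the analogous classes with $p$-summable minors, $p>1$, the two answers can differ \cite{Ma}. To our knowledge, it has remained undecided whether $\Cart=\cart$ for $n,m\ge2$. In Section \ref{sec:euclid} we prove the following result.

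\begin{Theorem}\label{thm:main}
For all $n,m\ge1$,
\begin{equation}
\Cart(\Om\times\R^m)=\cl(\cl(\mathcal G))=\cart(\Om\times\R^m).
\end{equation}
More precisely, there is $C=C(\Om,m)$ such that every $T\in\cart(\Om\times\R^m)$ is the weak limit of currents $T_j\in\cl(\mathcal G)$ with $\M(T_j)\le C\,\M(T)$ and $\sup_j\|u_{T_j}\|_{L^1}<+\infty$.
\end{Theorem}

By \cite{Mu98}, the number of passages to the limit cannot be reduced in general. Theorem \ref{thm:main} also bears on the standard lower bound
\[
\overline{\mathcal A}_{L^1}(u;\Om)\ge\inf\{\M(T):T\in\cart(\Om\times\R^m),\ u_T=u\},
\]
which can be strict \cite{GMS93,Sc}. This bound cannot be improved by replacing $\cart$ with a smaller closed class containing the smooth graphs, because there is none.

In Section \ref{sec:manifolds} we impose boundary values and a target constraint. Let $X$ be a smooth compact connected oriented $n$-manifold, possibly with boundary. Let $Y$ be either a smooth compact connected manifold without boundary, or $\R^m$. Given a smooth $f:X\to Y$, let $\mathcal G_f$ be the set of graphs of smooth maps homotopic to $f$ relative to $\partial X$. Let $\cart_f$ be the set of Cartesian currents in $X\times Y$ (Definition \ref{def:cart}) of the form $G_f+\partial R$, with $R$ an integral current in $X\times Y$. In this setting $\cl$ refers to weakly convergent sequences with equibounded masses and with supports in a common compact set.

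\begin{Theorem}\label{thm:manifold}
The class $\cart_f$ is closed, and
\begin{equation}
\cl(\cl(\mathcal G_f))=\cart_f .
\end{equation}
\end{Theorem}

No assumption on the topology of $Y$ is made. Here are three consequences.
\begin{itemize}
\item If $Y=\R^m$, every Cartesian current with $\partial T=\partial G_f$ belongs to $\cart_f$. So all such competitors for the Cartesian Plateau problem are double limits of smooth graphs with boundary datum $f$.
\item If $X=\mathbb S^n$ and $Y=\mathbb S^k$ with $n>k\ge1$, all Cartesian currents are homologous. Each of them is therefore reached from each homotopy class.
\item If $X$ is a disk, $Y$ is a $2$-torus and $f$ is constant, then $G_f+(\delta_{x_1}-\delta_{x_0})\times\cur Y$ belongs to $\cart_f$. Thus nonspherical cycles can concentrate at points. This does not happen under a bound on the Dirichlet energy; see \cite{GM} for the closure problem in that setting.
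\end{itemize}

Finally, in Section \ref{sec:rate} we quantify the failure of a single passage to the limit. Let $\F(S)$ be the infimum of $\M(A)+\M(B)$ over all integer rectifiable currents $A,B$ with $S=A+\partial B$ in $\Om\times\R^m$.

\begin{Theorem}\label{thm:rate}
Let $\Om=(0,1)^n$. There is $C=C(n,m)$ with the following property. If $T\in\cart(\Om\times\R^m)$ is supported in $\Om\times[0,1]^m$ and $\eta\in(0,1)$, there is a smooth map $v$ with
\begin{equation}\label{eq:rate}
\F(G_v-T)\le\eta\,\M(T),\qquad \mathcal A(v;\Om)\le C\eta^{-1}\M(T).
\end{equation}
For $m\ge2$, the factor $C\eta^{-1}$ cannot be replaced by any $o(\eta^{-1})$ independent of $T$.
\end{Theorem}

The proofs have two steps. In Section \ref{sec:rounding} we push a current onto a cubical grid by increasing functions of the single coordinates. Unlike radial projections, these maps preserve the Cartesian axioms. The choice of the deformation by averaging goes back to Federer and Fleming \cite{FF}, and its version with random translations to White \cite{W99}. In Section \ref{sec:moves} we write the difference between the resulting cycle and a reference graph as a sum of boundaries of cubes, and realize each boundary by modifying a map. Decompositions into boundaries of cubes were used by Young \cite{Y}. The modification is modeled on the dipoles of \cite{BCL,GMS} and on the thin tubes of \cite{W84}.

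We point out what is not obtained here. The masses $\M(T_j)$ in Theorem \ref{thm:main} are only shown to be bounded, not to converge to $\M(T)$. Moreover, we do not characterize $\cl(\mathcal G)$, nor the domain or the value of $\overline{\mathcal A}_{L^1}$.

\section{Preliminaries}\label{sec:prelim}

We use the basic calculus of currents (slicing, the homotopy formula, the constancy theorem) as in \cite[Chapter 4]{Fe}. We write $\I_p(Z)$ for the integral $p$-currents with compact support in $Z$. Manifolds are embedded in Euclidean spaces. For a Lipschitz map $v:X\to Y$ we set $G_v:=(\id,v)_\#\cur X$.

\begin{Theorem}[\textbf{Federer--Fleming}]\label{thm:FF}
Let $Z\subset\R^N$ be a compact Lipschitz neighborhood retract, and let $(S_h)\subset\I_p(Z)$ have equibounded masses and boundary masses. Along a subsequence, $S_h-S=A_h+\partial B_h$, where $S,A_h,B_h$ are integral currents in $Z$ and $\M(A_h)+\M(B_h)\to0$. If $\partial S_h$ is independent of $h$, then along this subsequence $S_h-S\in\partial\I_{p+1}(Z)$ for $h$ large.
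\end{Theorem}
\begin{proof}
See \cite[4.2.17 and 4.4.2]{Fe}.
\end{proof}

In particular, Lipschitz push-forwards are continuous along weakly convergent sequences of this kind.

\subsection{Cartesian currents}

\begin{Definition}[\textbf{Cartesian current}]\label{def:cart}
A current $T\in\I_n(X\times Y)$ is Cartesian if $\partial T$ is supported in $\partial X\times Y$, $\pi_\#T=\cur X$, and $T(\varphi\,dx)\ge0$ for all $\varphi\ge0$. Here $dx$ is the volume form of $X$.
\end{Definition}

Such a current may charge $\partial X\times Y$. By the area formula, the last two conditions are equivalent to the following description \cite[Section 4.2.3]{GMS}. There are a null set $E\subset X$ and a partition of $X\setminus E$ into countably many Borel sets, over each of which $T$ is a positively oriented Lipschitz graph of multiplicity one. Consequently $(\Phi\times\Psi)_\#T$ is Cartesian whenever $T$ is Cartesian, $\Phi$ is an orientation preserving bi-Lipschitz homeomorphism, and $\Psi$ is Lipschitz.

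The next lemma allows us to work with Lipschitz maps.

\begin{Lemma}[\textbf{Smoothing}]\label{lem:smooth}
Let $v:X\to Y$ be Lipschitz and equal to a smooth map $f$ on $\partial X$. There are smooth maps $v_i\to v$ uniformly, homotopic to $v$ relative to $\partial X$, with $G_{v_i}\rightharpoonup G_v$ and $\M(G_{v_i})\to\M(G_v)$. The same holds for $X=\overline\Om$ and $Y=\R^m$.
\end{Lemma}
\begin{proof}
Choose smooth maps $\psi_i$, compactly supported in $X\setminus\partial X$, converging to $v-f$ in $W^{1,n+1}$. Set $v_i:=\Pi(f+\psi_i)$, where $\Pi$ is the nearest point projection onto $Y$. Then $v_i\to v$ uniformly and in $W^{1,n+1}$, so all minors of $\nabla v_i$ converge in $L^1$. For $i$ large, projecting the linear homotopy between $v$ and $v_i$ gives the required homotopy.
\end{proof}

\subsection{Cubical complexes and collars}\label{sec:cubical}

A \emph{cubical complex} in $\R^N$ is a finite union of closed faces, of any dimension, of the unit grid. Every smooth compact manifold is bi-Lipschitz homeomorphic to a cubical complex, with its boundary corresponding to a subcomplex. Indeed, take a smooth triangulation \cite{Mun}, realize it in a standard simplex, and apply the map $z\mapsto z/\max_iz_i$. The same holds for $\overline\Om$, which is bi-Lipschitz homeomorphic to the closure of a smooth domain \cite[Theorem 5.1 and Remark 5.3]{BZ}.

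We therefore identify $X$, or $\overline\Om$, with a cubical complex $K\subset\R^{N_1}$, and a compact target $Y$ with a connected cubical complex $L\subset\R^{N_2}$. When $Y=\R^m$ we take $L=[-r,r]^m$, with $r\in\mathbb N$ large. These identifications preserve integral and Cartesian currents. They change masses by factors that do not depend on $r$. Set $N:=N_1+N_2$.

Given $\eps$ with $1/\eps\in\mathbb N$, we subdivide $K$ and $L$ by the grid of side $\eps$; from now on \emph{face} and \emph{vertex} refer to this grid. A \emph{cubical chain} is an integer combination of oriented faces $\sigma\times\tau$ of $K\times L$. The letter $Q$ denotes an $n$-face of $K$, oriented as $X$, and $\lambda Q$ is the concentric cube of side $\lambda\eps$. Over the interior of each $Q$, the positivity condition in Definition \ref{def:cart} is a linear inequality, so it passes to weak limits.

If $\partial K\neq\emptyset$, fix a bi-Lipschitz collar $c:[0,1]\times\partial K\to K$ with $c(0,x)=x$. For $t\in(0,1/2)$ set $K_t:=K\setminus c([0,t)\times\partial K)$, and define $\phi_t:K\to K_t$ by
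\begin{equation}\label{eq:phi}
\phi_t(c(s,x)):=c(t+s/2,x)\quad\text{for }s\le2t,\qquad \phi_t:=\id\quad\text{on }K_{2t}.
\end{equation}
The maps $\phi_t$ are uniformly bi-Lipschitz and tend uniformly to the identity as $t\to0^+$.

\section{Approximation by cubical Cartesian currents}\label{sec:rounding}

In this section $C$ denotes constants depending only on $N$.

\begin{Proposition}[\textbf{Rounding}]\label{prop:round}
Let $f:K\to L$ be Lipschitz. Let $\mathcal S$ be a family of at most eight nonzero integral currents in $K\times L$, containing every nonzero boundary of its members. There are smooth product maps $\Theta_h=\Theta'_h\times\Theta''_h$ of $\R^{N_1}\times\R^{N_2}$ such that, setting $H_h(t,z):=(1-t)z+t\Theta_h(z)$, the following hold.
\begin{itemize}
\item[(i)] For $t\in[0,1]$, the map $H_h(t,\cdot)=H'_h(t,\cdot)\times H''_h(t,\cdot)$ sends every face into itself, and $H'_h(t,\cdot)$ is an orientation preserving diffeomorphism of every face of $K$.
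\item[(ii)] For $S\in\mathcal S$ we have $\M(\Theta_{h\#}S)\le C\,\M(S)$. The image of $\cur{0,1}\times S$ under $(t,z)\mapsto(\eps t,H_h(t,z))$ has mass at most $C\eps\,\M(S)$.
\item[(iii)] For $S\in\mathcal S$, the currents $\Theta_{h\#}S$ converge weakly to a cubical chain $S^\eps$, which is Cartesian if $S$ is. Moreover
\begin{equation}\label{eq:flat}
S^\eps-S=\partial B_S+B_{\partial S},\qquad \M(B_S)\le C\eps\,\M(S),\qquad \M(B_{\partial S})\le C\eps\,\M(\partial S),
\end{equation}
with $B_S,B_{\partial S}$ integral currents in $K\times L$. If $\partial S$ is supported in $\partial K\times L$, so is $B_{\partial S}$.
\item[(iv)] The maps $f_h:=\Theta''_h\circ f\circ(\Theta'_h)^{-1}$ satisfy $G_{f_h}=\Theta_{h\#}G_f$. There are $\lambda_h\to1$ and vertices $b_Q$ of $L$ such that $f_h\equiv b_Q$ on $\lambda_hQ$ for every $Q$.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Step 1: the maps.} Fix $\rho\in C^\infty_c((0,1))$ with $\rho\ge0$ and $\int\rho=1$. Let $\delta\in(0,1/2)$ and $a\in(0,1/2)^N$. Set $\kappa_i:=\delta$ for $i\le N_1$ and $\kappa_i:=0$ for $i>N_1$. Define $\vartheta_i:\R\to\R$ by
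\[
\vartheta_i(0)=0,\qquad \vartheta_i'(t)=\kappa_i+\frac{1-\kappa_i}{\delta}\sum_{j\in\Z}\rho\Big(\frac{t-j-a_i}{\delta}\Big).
\]
This function is nondecreasing and fixes the integers. For $i\le N_1$ it is a diffeomorphism. Outside the \emph{transition set} $\Z+(a_i,a_i+\delta)$ we have
\begin{equation}\label{eq:near}
\dist(\vartheta_i(t),\Z)<\delta,\qquad\text{and}\qquad \vartheta_i(t)\in\Z\quad\text{if }i>N_1.
\end{equation}
Set $\Theta(z):=(\eps\vartheta_i(z_i/\eps))_{i=1}^N$. Then (i) holds for every $a$ and $\delta$, and $|\Theta(z)-z|\le\sqrt N\eps$.

\emph{Step 2: averaging.} The differential $D\Theta(z)$ is diagonal, with entries $d_i(z):=\vartheta_i'(z_i/\eps)$. Let $\chi_i(z)$ be $1$ if $z_i/\eps$ lies in the $i$-th transition set, and $0$ otherwise. Define
\[
J:=\prod_{i=1}^N(1+d_i),\qquad J_p^*:=\sum_{\substack{\alpha\subset\{1,\dots,N\}\\ \#\alpha=p}}\ \sum_{j\notin\alpha}\chi_j\prod_{i\in\alpha}d_i .
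\]
Let $\mathbb E$ denote the average over $a\in(0,1/2)^N$. For fixed $z$, the quantities $d_i$ and $\chi_i$ depend only on $a_i$, and satisfy $\mathbb E\,d_i\le3$ and $\mathbb E\,\chi_i\le2\delta$. Hence $\mathbb EJ\le4^N$ and $\mathbb EJ_p^*\le2N4^N\delta$. Therefore
\[
W_\delta(a):=\sum_{S\in\mathcal S}\frac1{\M(S)}\int\big(J+\delta^{-1}J^*_{\dim S}\big)\,d\|S\|
\]
satisfies $\mathbb EW_\delta\le C$. By Fatou's lemma, $\liminf_{l\to+\infty}W_{1/l}(a)\le C$ on a set of values of $a$ of positive measure.

For each $Q$, let $x_Q\in Q$ be the point whose $i$-th coordinate belongs to $\eps(\Z+a_i)$ for all directions $i$ tangent to $Q$. It depends only on $a_1,\dots,a_{N_1}$. By Fubini's theorem, for almost every $a$,
\begin{equation}\label{eq:generic}
\text{the $j$-th coordinate of }f(x_Q)\text{ is not in }\eps(\Z+a_{N_1+j}),\quad\text{for all }Q\text{ and }j.
\end{equation}
We fix $a$ with both properties, and $\delta_h\to0$ with $W_{\delta_h}(a)\le C+1$. Let $\Theta_h$ be the corresponding maps.

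\emph{Step 3: proof of (ii) and (iii).} The norm of the action of $D_zH_h(t,z)$ on $p$-vectors is at most $J(z)$, and $|\partial_tH_h|\le\sqrt N\eps$. Since $\int J\,d\|S\|\le C\,\M(S)$, we obtain (ii).

By Theorem \ref{thm:FF}, along a subsequence, $\Theta_{h\#}S\rightharpoonup S^\eps$ and $H_{h\#}(\cur{0,1}\times S)\rightharpoonup B_S$ for all $S\in\mathcal S$, and the limits are integral. The homotopy formula gives \eqref{eq:flat}, and the assertion on the support follows from (i). If $S$ is Cartesian, so are $\Theta_{h\#}S$ and their limit.

Let $p:=\dim S$, and let $\Sigma_p$ be the $p$-skeleton of the grid. If $\dist(\Theta_h(z),\Sigma_p)>\sqrt N\eps\delta_h$, then by \eqref{eq:near} at least $p+1$ of the numbers $\chi_j(z)$ equal $1$. At such a point, the norm of $D\Theta_h$ on $p$-vectors, which is $\max_{\#\alpha=p}\prod_{i\in\alpha}d_i$, is at most $J_p^*$. Thus
\[
\|\Theta_{h\#}S\|\big(\{\dist(\cdot,\Sigma_p)>\sqrt N\eps\delta_h\}\big)\le\int J_p^*\,d\|S\|\le C\delta_h\M(S)\to0 .
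\]
So $S^\eps$ is supported in $\Sigma_p$. For the same reason $\partial S^\eps=(\partial S)^\eps$ is supported in $\Sigma_{p-1}$. The constancy theorem, applied in each open $p$-face, shows that $S^\eps$ is a cubical chain.

\emph{Step 4: proof of (iv).} The identity $G_{f_h}=\Theta_{h\#}G_f$ follows from (i). Set $\lambda_h:=1-2\delta_h$. By \eqref{eq:near}, the set $(\Theta'_h)^{-1}(\lambda_hQ)$ lies within distance $\sqrt n\eps\delta_h$ of $x_Q$. By \eqref{eq:generic} and the continuity of $f$, for $h$ large the image of this set under $f$ lies in a fixed box on which $\Theta''_h$ is equal to a fixed vertex $b_Q$. We discard the remaining finitely many $h$.
\end{proof}

\section{Cubical Cartesian currents are limits of graphs}\label{sec:moves}

\begin{Definition}[\textbf{Admissible sequence}]
A sequence of Lipschitz maps $v_h:K\to L$ is admissible, with limit $P$ and values $(e_Q)$, if $\sup_h\M(G_{v_h})<+\infty$, $G_{v_h}\rightharpoonup P$, and there are $\lambda_h\to1$, $\lambda_h<1$, such that $v_h\equiv e_Q$ on $\lambda_hQ$ for every $Q$.
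\end{Definition}

For $q\ge1$ let $I:=[0,1]^{q-1}$. A \emph{$q$-cell based at $e\in L$} is a Lipschitz map $\Gamma:[0,1]\times I\to L$ such that
\[
\Gamma\equiv e\qquad\text{on }(\{0\}\times I)\cup([0,1]\times\partial I).
\]
In particular, a $1$-cell based at $e$ is a path starting at $e$. We write $\cur\Gamma:=\Gamma_\#\cur{[0,1]\times I}$. We denote by $\vol(\cdot)$ the integral of the Jacobian of a map, with the value $1$ for a map defined on a point.

\begin{Lemma}[\textbf{Adding a boundary}]\label{lem:move}
Let $(v_h)$ be admissible, with limit $P$ and values $(e_Q)$. Fix $Q$, a $p$-dimensional face $\sigma\subseteq Q$, and a $q$-cell $\Gamma$ based at $e_Q$, where $p+q=n+1$. For $h$ large, $v_h$ can be deformed by a homotopy supported in the interior of $Q$ into a map $\tilde v_h$, so that $(\tilde v_h)$ is admissible with limit
\begin{equation}\label{eq:move}
P\pm\partial(\cur\sigma\times\cur\Gamma).
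\end{equation}
The sign does not depend on $\Gamma$, and is $(-1)^n$ if $\sigma=Q$. The values are unchanged, except that $e_Q$ becomes $\Gamma(1)$ if $q=1$. Moreover
\begin{equation}\label{eq:cost}
\limsup_{h\to+\infty}\M(G_{\tilde v_h})\le\limsup_{h\to+\infty}\M(G_{v_h})+\Ha^p(\sigma)\,\vol(\Gamma(1,\cdot))+\Ha^{p-1}(\partial\sigma)\,\vol(\Gamma),
\end{equation}
where the last term is absent if $p=0$.
\end{Lemma}

\begin{proof}
Write $e:=e_Q$, and choose coordinates $x=(x',x'')$ in which $Q=[0,\eps]^p\times[0,\eps]^{q-1}$ and $\sigma=\{x''=0\}$. We compute with the orientations given by these coordinates, which affects only the sign in \eqref{eq:move}. For $x'\in\sigma$ let $\zeta_h(x'):=\min\{1,h\,\dist(x',\partial\sigma)\}$, with $\zeta_h:=1$ if $p=0$. For $h>2/\eps$ define $w_h:Q\to L$ by
\[
w_h(x',x''):=\begin{cases}\Gamma(\zeta_h(x'),hx'')&\text{if }hx''\in I,\\ e&\text{otherwise.}\end{cases}
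\]
This map is Lipschitz and equals $e$ on $\partial Q$. Replacing $\zeta_h$ by $t\zeta_h$, $t\in[0,1]$, gives a homotopy to the constant $e$ relative to $\partial Q$. At distance at least $1/h$ from $\partial Q$, we have $w_h=e$ if $q\ge2$, and $w_h=\Gamma(1)$ if $q=1$.

We first compute the limit of the graphs. Set
\[
F_h(x',s,\xi):=(x',\xi/h,\Gamma(s,\xi)),\qquad E_h:=\{(x',s)\in\sigma\times[0,1]:s\le\zeta_h(x')\}.
\]
Since $G_{\zeta_h}-\cur\sigma\times\delta_0=(-1)^p\partial\cur{E_h}$, we have
\begin{equation}\label{eq:Dh}
D_h:=G_{w_h}-\cur Q\times\delta_e=(-1)^pF_{h\#}(\partial\cur{E_h}\times\cur I)=(-1)^p\partial F_{h\#}\cur{E_h\times I}.
\end{equation}
The last equality holds because $F_h$ is independent of $s$ on $E_h\times\partial I$, so that this part of the boundary has zero push-forward. The sets $E_h$ converge in measure to $\sigma\times[0,1]$, and $F_h$ converges to $(x',0,\Gamma(s,\xi))$ in the Lipschitz norm. Hence
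\begin{equation}\label{eq:Dlim}
D_h\rightharpoonup(-1)^p\partial(\cur\sigma\times\cur\Gamma).
\end{equation}

Next we estimate the area of the graph of $w_h$ over $\{hx''\in I\}$. Where $\zeta_h=1$, this graph is parametrized by $(x',\xi/h,\Gamma(1,\xi))$. The upper limit of the area of this part is at most $\Ha^p(\sigma)\vol(\Gamma(1,\cdot))$. The set $\{\zeta_h<1\}$ consists of $2p$ layers, one along each facet of $\sigma$. Over such a layer the graph is congruent to a part of the image of
\[
(\hat x,s,\xi)\mapsto(\hat x,s/h,\xi/h,\Gamma(s,\xi)),\qquad \hat x\in[0,\eps]^{p-1},\ (s,\xi)\in[0,1]\times I .
\]
The upper limit of the total area of these parts is at most $\Ha^{p-1}(\partial\sigma)\vol(\Gamma)$. In particular $\sup_h\M(D_h)<+\infty$.

Finally, let $\Lambda_h$ be the homothety of $Q$ onto $\lambda_hQ$. Set $\tilde v_h:=w_h\circ\Lambda_h^{-1}$ on $\lambda_hQ$, and $\tilde v_h:=v_h$ elsewhere. Then $G_{\tilde v_h}=G_{v_h}+(\Lambda_h\times\id)_\#D_h$. The maps $\Lambda_h$ are contractions and tend to the identity in $C^1$. Thus \eqref{eq:move} follows from \eqref{eq:Dlim}, and \eqref{eq:cost} follows from the preceding area estimates.
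\end{proof}

\begin{Lemma}[\textbf{Polytopes as based cells}]\label{lem:cell}
Let $\tau\subset L$ be an oriented convex polytope of dimension $q\ge2$, and let $e\in L$. There is a $q$-cell $\Gamma$ based at $e$ with $\cur\Gamma=\cur\tau$. If $e$ is an extreme point of $\tau$, we can also require $\vol(\Gamma)=\Ha^q(\tau)$ and $\vol(\Gamma(1,\cdot))=\Ha^{q-1}(\partial\tau)$.
\end{Lemma}

\begin{proof}
Let $e_0$ be an extreme point of $\tau$. Choose a Lipschitz map $g:I\to\partial\tau$ that sends $\partial I$ to $e_0$ and the interior of $I$ homeomorphically onto $\partial\tau\setminus\{e_0\}$. Composing with a reflection of $I$ if necessary, we have $g_\#\cur I=\partial\cur\tau$. Then $\Gamma_0(s,\xi):=e_0+s(g(\xi)-e_0)$ is a cell based at $e_0$. It covers almost every point of $\tau$ exactly once, and $\cur{\Gamma_0}=\cur\tau$. This settles the case $e=e_0$.

In general, let $\gamma:[0,1]\to L$ be a Lipschitz path from $e$ to $e_0$, and let $U:=[\frac12,1]\times[\frac14,\frac34]^{q-1}$. Choose a Lipschitz function $\psi:[0,1]\times I\to[0,1]$ equal to $1$ on $U$ and to $0$ on $(\{0\}\times I)\cup([0,1]\times\partial I)$. Let $\Gamma$ be the rescaled copy of $\Gamma_0$ on $U$, and $\gamma\circ\psi$ outside $U$. Outside $U$ the differential has rank at most $1<q$, so $\cur\Gamma=\cur{\Gamma_0}$.
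\end{proof}

\begin{Proposition}[\textbf{Approximation by graphs}]\label{prop:graphs}
Let $T=G_f+\partial R$ be Cartesian, with $R\in\I_{n+1}(K\times L)$. Apply Proposition \ref{prop:round} to a family containing $T$, $G_f$ and $R$ (the latter if nonzero). Then there are Lipschitz maps $v_h:K\to L$, homotopic to $f_h$ relative to $\partial K$, such that
\[
\sup_h\M(G_{v_h})<+\infty,\qquad G_{v_h}\rightharpoonup T^\eps .
\]
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:round}, the sequence $(f_h)$ is admissible with limit $G_f^\eps$ and values $(b_Q)$, and $T^\eps=G_f^\eps+\partial R^\eps$. Since $K$ has dimension $n$, we can write
\begin{equation}\label{eq:R}
R^\eps=(-1)^n\sum_Q\cur Q\times\gamma_Q+\sum_{i=1}^l\cur{\sigma_i}\times\cur{\tau_i}.
\end{equation}
Here the $\gamma_Q$ are cubical $1$-chains in $L$, and the $\sigma_i\times\tau_i$ are oriented faces, possibly repeated, with $\dim\tau_i\ge2$.

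Since $T^\eps$ is Cartesian, the coefficients in $T^\eps$ of the faces $Q\times\{y\}$, for fixed $Q$, are nonnegative integers with sum $1$. So exactly one such face occurs, say $Q\times\{c_Q\}$. The corresponding face of $G_f^\eps$ is $Q\times\{b_Q\}$. The boundary of the last sum in \eqref{eq:R} contains no face of this type. Therefore
\[
\partial\gamma_Q=\delta_{c_Q}-\delta_{b_Q}.
\]

There is a path along edges from $b_Q$ to $c_Q$ whose associated current is $\gamma_Q$. Indeed, take any edge path between these vertices. Its current differs from $\gamma_Q$ by a sum of closed edge paths. Since the $1$-skeleton of $L$ is connected, each of these can be attached at $b_Q$ by an arc traveled once in each direction.

We now apply Lemma \ref{lem:move} finitely many times, starting from $(f_h)$. For each $i$, choose $Q\supset\sigma_i$ and use the cell based at $b_Q$ given by Lemma \ref{lem:cell}. We orient it so as to add $\partial(\cur{\sigma_i}\times\cur{\tau_i})$ to the limit. These steps do not change the values $(b_Q)$. Then, for each $Q$, we use $\sigma=Q$ and the edge path found above, which adds $(-1)^n\partial(\cur Q\times\gamma_Q)$. The resulting sequence is admissible with limit $G_f^\eps+\partial R^\eps=T^\eps$.
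\end{proof}

\section{The closure of smooth graphs in $\Om\times\R^m$: Theorem \ref{thm:main}}\label{sec:euclid}

We start by reducing to integral currents. Recall that $\overline\Om$ is identified with $K$.

\begin{Lemma}[\textbf{Truncation}]\label{lem:trunc}
Let $T\in\cart(\Om\times\R^m)$. There are Cartesian currents $S_j\in\I_n(\overline\Om\times\R^m)$ with $\M(S_j-T)\to0$ and $\sup_j\|u_{S_j}\|_{L^1}<+\infty$. If $T$ is supported in $\Om\times[0,1]^m$, they can be taken in $\overline\Om\times[0,1]^m$.
\end{Lemma}

\begin{proof}
Let $\Pi_r$ be the nearest point projection onto $[-r,r]^m$. Since $\M(T)<+\infty$, there are $s_i\to+\infty$ such that the masses of the slices of $T$ on $\{|y|=s_i\}$ tend to $0$. The currents $(\id\times\Pi_r)_\#(T\mres\{|y|<s_i\})$ therefore converge in mass to an integer rectifiable current $T_r$ without boundary in $\Om\times\R^m$. This current is Cartesian, with $u_{T_r}=\Pi_r\circ u_T$, and
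\[
\M(T_r-T)\le2\|T\|(\{y\notin[-r,r]^m\})\to0\qquad\text{as }r\to+\infty .
\]
For almost every small $t$, the current $T_r\mres(K_t\times\R^m)$ is integral, with boundary over $\partial K_t$. Its push-forward $S$ by $\phi_t^{-1}\times\id$ (see \eqref{eq:phi}) is Cartesian and coincides with $T_r$ over $K_{2t}$. Hence
\[
\M(S-T_r)\le C\|T_r\|((\Om\setminus K_{2t})\times\R^m)\to0\qquad\text{as }t\to0^+,
\]
and $\|u_S\|_{L^1}\le C\|u_T\|_{L^1}$. It remains to choose first $r$ large and then $t$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inclusions $\cl(\cl(\mathcal G))\subset\Cart\subset\cart$ follow from the definition and the closure theorem. Let $T\in\cart(\Om\times\R^m)$, and let $S$ be one of the currents of Lemma \ref{lem:trunc}. Choose $L=[-r,r]^m$ so that $S$ is supported in $K\times L$.

Let $\Xi(t,x,y):=(x,ty)$, and set
\[
R:=\Xi_\#(\cur{0,1}\times S),\qquad V:=\Xi_\#(\cur{0,1}\times\partial S).
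\]
The homotopy formula gives $S-V=G_0+\partial R$, where $G_0$ is the graph of the zero map. Since $V$ is supported in $\partial K\times L$, the current $S-V$ is Cartesian. We apply Proposition \ref{prop:round} with $f=0$ to the family formed by $S$, $S-V$, $G_0$, $R$ and their boundaries.

By Proposition \ref{prop:graphs}, $(S-V)^\eps$ is a weak limit of Lipschitz graphs with equibounded area. These maps take values in $L$ and vanish on $\partial\Om$. By Lemma \ref{lem:smooth} and a diagonal argument, they can be replaced by uniformly bounded smooth maps. The currents $\Theta_{h\#}V$ are supported in $\partial K\times L$, so $(S-V)^\eps$ and $S^\eps$ coincide in $\Om\times\R^m$. We conclude that
\begin{equation}\label{eq:first}
S^\eps\mres(\Om\times\R^m)\in\cl(\mathcal G),\qquad \M(S^\eps)\le C\,\M(S),
\end{equation}
with $C=C(\Om,m)$.

By \eqref{eq:flat}, $S^\eps\to S$ in the flat norm as $\eps\to0$. Since masses and supports are bounded, we also have
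\[
\|u_{S^\eps}\|_{L^1}=S^\eps(|y|\,dx)\to S(|y|\,dx)=\|u_S\|_{L^1}.
\]
For each $j$ choose $\eps_j$ so that the flat distance from $S_j^{\eps_j}$ to $S_j$, and the difference of the two $L^1$ norms, are less than $1/j$. For $j$ large, the currents $T_j:=S_j^{\eps_j}\mres(\Om\times\R^m)$ have all the required properties.
\end{proof}

\section{An extension to maps between manifolds: Theorem \ref{thm:manifold}}\label{sec:manifolds}

We treat the two inclusions separately.

\begin{Proposition}[\textbf{Closure}]
The class $\cart_f$ is closed and contains $\mathcal G_f$.
\end{Proposition}

\begin{proof}
If $v$ is smooth and homotopic to $f$ relative to $\partial X$, the homotopy can be taken Lipschitz. The homotopy formula then shows that $G_v-G_f$ is a boundary. All elements of $\cart_f$ have boundary $\partial G_f$. By Theorem \ref{thm:FF}, a limit of a sequence in $\cart_f$ with equibounded masses and supports is integral and homologous to $G_f$. The conditions in Definition \ref{def:cart} pass to the limit.
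\end{proof}

\begin{Proposition}[\textbf{Density}]
Every $T\in\cart_f$ is the weak limit, as $\eps\to0$, of currents $T_\eps\in\cl(\mathcal G_f)$ with supports in a common compact set and $\limsup_{\eps\to0}\M(T_\eps)\le C(X,Y)\,\M(T)$.
\end{Proposition}

\begin{proof}
Write $T=G_f+\partial R$. If $Y=\R^m$, choose $L$ so that $K\times L$ contains the supports of $G_f$ and $R$. Apply Proposition \ref{prop:round} to $T$, $G_f$, $R$ and their boundaries, and let $v_h$ be given by Proposition \ref{prop:graphs}. If $\partial X=\emptyset$, Lemma \ref{lem:smooth} and \eqref{eq:flat} show that $T_\eps:=T^\eps$ is as required.

Suppose $\partial X\ne\emptyset$ and $\eps<1/2$. On $\partial K$ we have $v_h=f_h$, and we restore the datum $f$ in a collar. Define $\hat v_h:K\to L$ by
\begin{equation}\label{eq:hat}
\begin{aligned}
&\hat v_h:=v_h\circ\phi_\eps^{-1}&&\text{on }K_\eps,\\
&\hat v_h\big(c(\eps t,H'_h(t,x))\big):=H''_h(t,f(x))&&\text{for }t\in[0,1],\ x\in\partial K .
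\end{aligned}
\end{equation}
By Proposition \ref{prop:round}(i), $\hat v_h$ is well defined and Lipschitz, and it equals $f$ on $\partial K$.

We check that $\hat v_h$ is homotopic to $f$ relative to $\partial K$. First deform $v_h$ into $f_h=H''_h(1,\cdot)\circ f\circ H'_h(1,\cdot)^{-1}$. Then replace $H_h(t,\cdot)$ by $H_h(\mu t,\cdot)$ in both lines of \eqref{eq:hat}, and let $\mu$ decrease from $1$ to $0$. The final map equals $f\circ\phi_\eps^{-1}$ on $K_\eps$ and is constant along the segments of the collar. Shrinking the collar deforms it into $f$.

Up to orientation, the graph of $\hat v_h$ over the collar is the image of $\cur{0,1}\times\partial G_f$ under $(t,z)\mapsto(\eps t,H_h(t,z))$, followed by the Lipschitz map $(s,x,y)\mapsto(c(s,x),y)$. By Proposition \ref{prop:round}(ii), its mass is at most $C\eps\,\M(\partial G_f)$. Hence the graphs $G_{\hat v_h}$ have equibounded mass, and a subsequence converges to
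\[
T_\eps=(\phi_\eps\times\id)_\#T^\eps+A_\eps,\qquad \M(A_\eps)\le C\eps\,\M(\partial G_f).
\]
By Lemma \ref{lem:smooth}, $T_\eps\in\cl(\mathcal G_f)$. The mass bound follows from $\M(T^\eps)\le C\,\M(T)$. Finally, the maps $\phi_\eps$ are uniformly Lipschitz and converge uniformly to the identity. Together with \eqref{eq:flat} and the homotopy formula, this gives $T_\eps\rightharpoonup T$.
\end{proof}

The two propositions prove Theorem \ref{thm:manifold}.

\section{The area of the approximating graphs: Theorem \ref{thm:rate}}\label{sec:rate}

Here $K=[0,1]^n$, $L=[0,1]^m$, and $C$ depends only on $n$ and $m$. Note that $\M(T)\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:rate}: upper bound]
By Lemma \ref{lem:trunc} there is a Cartesian $S\in\I_n(K\times L)$ with $\M(S-T)\le\eps$. Apply Proposition \ref{prop:round} to $S$ and $\partial S$, and set $P:=S^\eps\mres(\Om\times\R^m)$. Then
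\[
\F(P-T)\le C\eps\,\M(T),
\]
and $P$ is a sum of at most $C\,\M(T)\eps^{-n}$ oriented faces $\sigma\times\tau$, counted with repetition.

With $\Xi$ as in Section \ref{sec:euclid}, we have $P-G_0=\partial\,\Xi_\#(\cur{0,1}\times P)$ in $\Om\times\R^m$. Each face $\sigma\times\tau$ contributes the term $\pm\partial(\cur\sigma\times\cur{\hat\tau})$, where $\hat\tau$ is the convex hull of $\tau$ and $0$. The contribution vanishes unless $\hat\tau$ has dimension $q:=\dim\tau+1$. For $q=1$ there is exactly one face $Q\times\{c_Q\}$ for each $Q$, and its contribution is $(-1)^n\partial(\cur Q\times\cur{0,c_Q})$.

Starting from the sequence $v_h\equiv0$, we add these terms by Lemma \ref{lem:move}. We first add those with $q\ge2$, using the cells based at $0$ given by the second part of Lemma \ref{lem:cell}. In this case
\[
\Ha^q(\hat\tau)\le C\eps^{q-1},\qquad \Ha^{q-1}(\partial\hat\tau)\le C\eps^{q-2}.
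\]
Then we add those with $q=1$, using the segments from $0$ to $c_Q$. By \eqref{eq:cost}, each step increases the limiting area by at most $C\eps^{n-1}$.

We obtain Lipschitz maps $v_h$, vanishing on $\partial\Om$, with $\limsup_h\M(G_{v_h})\le C\eps^{-1}\M(T)$ and $G_{v_h}\rightharpoonup P$ in $\Om\times\R^m$. By Lemma \ref{lem:smooth} they can be taken smooth, and by Theorem \ref{thm:FF} we have $\F(G_{v_h}-P)\to0$. Choosing $\eps$ comparable to a small multiple of $\eta$, and then $h$ large, gives \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}: optimality]
Let $m\ge2$ and $k\ge8$. Let $\gamma$ be the oriented circle of radius $1/k$ centered at $y_0:=(\frac12,\frac12,0,\dots,0)$ in the $(y_1,y_2)$-plane. Divide $(0,1)$ into $k$ equal intervals $I_i$ with midpoints $t_i$, and set
\[
T:=G_0+\sum_{i=1}^k\cur{\Om\cap\{x_1=t_i\}}\times\gamma .
\]
This is a Cartesian current of mass $1+2\pi$. It suffices to show that, for a suitable $c_0=c_0(m)>0$, every smooth $v$ with $\F(G_v-T)<c_0/k$ has area at least $k/20$.

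We slice along the segments parallel to the $x_1$-axis. For a set of $(x_2,\dots,x_n)$ of measure at least $1/2$, the slices of $G_v$ and $T$ are at flat distance at most $2c_0/k$. Fix such a segment, and let $g$ be the restriction of $v$ to it.

Choose $\psi_i\in C_c^\infty(I_i;[0,1])$ with $\psi_i(t_i)=1$, $\int\psi_i\ge1/(2k)$ and $|\psi_i'|\le Ck$. Choose a $1$-form $\beta$ on $\R^m$, supported in $B_{2/k}(y_0)$, with $|\beta|\le C/k$, $|d\beta|\le C$ and $\gamma(\beta)=k^{-2}$. Let $A$ be the set of indices $i$ such that $g(I_i)$ misses $B_{2/k}(y_0)$. The form $\sum_{i\in A}\psi_i\beta$ and its differential are bounded by $C$, and this form vanishes on the graph of $g$. Testing with it gives
\[
k^{-2}\,\#A\le Cc_0/k .
\]
Similarly, let $A'$ be the set of indices $i$ such that $g(I_i)$ misses $B_{1/4}(0)$. Fix $\varphi\in C_c^\infty(B_{1/4}(0))$ with $\varphi(0)=1$. Testing with $\sum_{i\in A'}\psi_i(x_1)\varphi(y)\,dx_1$ gives $\#A'/(2k)\le Cc_0/k$.

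For $c_0$ small, at least $k/2$ of the sets $g(I_i)$ therefore meet both balls. The distance between these balls exceeds $1/5$, so $\int_0^1|g'|\ge k/10$. By Fubini's theorem, $\mathcal A(v;\Om)\ge k/20$.
\end{proof}

\end{document}
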